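# The Mirror Principle and a Fake Quintic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture of Maulik and Pandharipande that the degeneration equations of the pair ($\mathbb P^4$, quintic) determine the Gromov–Witten invariants of the quintic threefold. We construct a one-parameter deformation of these invariants which leaves the theory of $\mathbb P^4$ unchanged and solves the equations in all genera. The deformation begins in genus 51 and degree 20. It also satisfies every quantum Lefschetz relation that is universal in a sense made precise below.

## 1. Some Background

Let $Y\subset X=\mathbb P^4$ be a smooth quintic, and let $N_{g,d}$ be its Gromov–Witten invariant of genus $g$ and degree $d>0$. The mirror principle of Lian, Liu and Yau [LLY1] computes $N_{0,d}$ from stable maps to the ambient space. Their paper [LLY4] carries the method to higher genus for concave bundles. For the convex bundle $\mathcal O(5)$, a basic question remained: do the relations between the theories of $X$ and $Y$ determine all the $N_{g,d}$?

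Gathmann [Ga] obtained genus 0 and 1 from the relative theory of $(X,Y)$. Maulik and Pandharipande formulated his proposal in all genera. The degeneration of $X$ to the normal cone of $Y$ gives an infinite system of equations, whose unknowns are the $N_{g,d}$ and the relative invariants of $(X,Y)$. Conjecture 1 of [MP] asserts that the system determines these unknowns. Wu [Wu] proved this in genus 2 and 3.

Fan and Lee [FL] showed that $N_{g,d}$ is determined by $X$ and by lower invariants when $5d>2g-2$. In the work of Chen, Janda and Ruan [CJR], the remaining degrees enter through *effective invariants*. The structure theorems of [CGL], [GJR1], [GJR2] do not compute this remaining input. None of these results excludes that relations of higher genus or degree eventually determine it. We show that they do not.

**Theorem.** *Let $(g_0,d_0)$ be $(51,20)$ or $(76,30)$. There are polynomials $N_{g,d}(\varepsilon)\in\mathbb Q[\varepsilon]$, with $N_{g,d}(1)=N_{g,d}$, such that:*

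*(i) $N_{g,d}(\varepsilon)=N_{g,d}$ if $g<g_0$ or $d<d_0$, while*
$$N_{g_0,d_0}(\varepsilon)=N_{g_0,d_0}+(-1)^{g_0-1}(\varepsilon^{d_0}-1).$$

*(ii) For every $\varepsilon$, the numbers $N_{g,d}(\varepsilon)$ extend to a solution of the entire Maulik–Pandharipande system, with the true invariants of $\mathbb P^4$ as input.*

*(iii) For every $\varepsilon$, they satisfy all universal relations.*

The system in (ii) includes all genera, degrees, descendants and primitive insertions. A universal relation is one that comes from a cycle identity on the stack of curves with a line bundle and a section; see item 5 below. In both cases $5d_0=2g_0-2$, so the strict inequality of Fan and Lee cannot be relaxed within this class of relations.

Here is the idea. We degenerate $X$ to the normal cone of a K3 surface $S$, and let $Y$ acquire a component which is a conic bundle over $S$. We count a curve with weight $\varepsilon^c$, where $c$ is its degree on the component fibred over $S$. Degree could pass from one component to the other only through their intersection, and the holomorphic 2-form of $S$ prevents this on the level of virtual cycles. So the weighted counts obey the usual gluing laws. The same 2-form makes the weight invisible in $X$. In $Y$, it detects the discriminant curve of the conic bundle, which has genus $g_0$ and degree $d_0$.

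The degeneration of $Y$ is a form of the classical one of Tyurin [Ty]. The vanishing argument is the cosection method of Kiem and Li [KL]. We work over universal targets as in [AW], [ACGS], and resolve evaluation spaces as in [Ra], [ABPZ]. The weighted specialization appears to be new.

We do not decide whether the equations already fail in some genus between 4 and 50. The theorem does not conflict with the other algorithm of [MP], which computes all $N_{g,d}$ by degenerating the quintic itself.

## 2. Higher Genus

The first subsection constructs weighted classes and proves their gluing laws. The second proves the Theorem. Both use a vanishing lemma, whose proof is in the last subsection.

**1.** Coefficients are rational. We use the Chow groups of [Kr], the virtual pullbacks of [Ma], and the proper pushforwards of [BS]. Write $\mathfrak M(\mathfrak t)$ for the stack of prestable marked curves with a map to a stack $\mathfrak t$. If $\mathfrak t$ lies over a base, the maps are to its fibres.

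Suppose that $\mathcal T\to\mathfrak t$ is smooth, and let $M$ be a space of stable maps to $\mathcal T$. Then $M\to\mathfrak M(\mathfrak t)$ has a perfect obstruction theory given by $R\pi_*f^*T_{\mathcal T/\mathfrak t}$. We call its virtual pullback $\theta$. We always replace $\mathfrak M(\mathfrak t)$ by an open substack of finite type, with affine stabilizers, containing the image of $M$.

**2.** A smooth divisor in a smooth variety gives a smooth map to $\mathfrak A=[\mathbb A^1/\mathbb G_m]$. Fix relative discrete data $v$, with contact points $p_e$ of orders $w_e$. Let $\alpha_v$ be the class of the closure, in $\mathfrak M(\mathfrak A)$, of the locus where the curve is smooth and the section has divisor $\sum w_ep_e$. By [AMW], [AW], the cycle $\theta(\alpha_v)$ computes the relative invariants of [Li].

**3.** Let $\mathfrak a=[\mathbb A^2/\mathbb G_m]$, with weights $(1,-1)$ and coordinates $x,y$. It maps to $\mathbb A^1$ by $xy$. A simple degeneration has a smooth map to $\mathfrak a$. Let $\alpha$ be the class of the closure, in $\mathfrak M(\mathfrak a)$, of the part over $\mathbb A^1\setminus 0$. Its fibre at $0$ is
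$$0^!\alpha=\sum_\Gamma m_\Gamma\,\mathrm{gl}_*\alpha_\Gamma,\qquad m_\Gamma=\frac{\prod_e w_e}{|\mathrm{Aut}\,\Gamma|}.\tag{2.1}$$
Here $\Gamma$ runs over connected decorated bipartite graphs with edge weights $w_e>0$. The class $\alpha_\Gamma$ is the flat pullback of $\prod_v\alpha_v$ to the torsor of identifications of the line bundles at the nodes.

This is the identity behind the logarithmic proof of the degeneration formula ([ACGS], [KLR]). The components of the fibre correspond to rigid tropical maps to an interval, that is, to bipartite graphs. At a general point of such a component, the closure has equations $u_e^{w_e}=\lambda_e\cdot xy$, where the $u_e$ smooth the nodes and the $\lambda_e$ are units. This gives the multiplicity. Applying $\theta$ to (2.1) gives the formula of [Li].

**4.** *The Maulik–Pandharipande system.* Let $D=\mathrm{Bl}_{Y\times0}(X\times\mathbb A^1)$, with coordinate $s$ on $\mathbb A^1$. Its special fibre is $X\cup_YP$, where $P=\mathbb P(\mathcal O_Y(5)\oplus\mathcal O_Y)$. Let $j:Y\times\mathbb A^1\to D$ be the proper transform, and $H$ the hyperplane class. The cohomology of $D$ is spanned by the powers of $H$ and the classes $j_*\delta$, $\delta\in H^*(Y)$.

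Fix a genus, a degree and a list of descendant insertions. Let $J$ be the set of markings with insertions of the second kind. As a function of the $\delta$'s, the connected invariant of $X$ is pairing with a class $A\in H^*(Y^J)$. The degeneration formula reads
$$A=\sum_\Gamma m_\Gamma\,\mathrm{pr}_*\Big(\prod_{v\text{ over }X}R_v\prod_{v\text{ over }P}C_v\Big).\tag{2.2}$$
The product is taken on $Y^{E(\Gamma)\sqcup J}$, and $\mathrm{pr}$ is the projection to $Y^J$. The classes $R_v$ and $C_v$ are the connected relative virtual cycles of $X$ and $P$, capped with their insertions and pushed forward to powers of $Y$.

By [MP, Theorem 1], the $C_v$ are determined by the theory of $Y$. For a Calabi–Yau threefold this takes a simple form. If $v$ has $H$-degree zero, $C_v$ is a known class. If $v$ has genus $g$ and $H$-degree $d>0$, then
$$C_v=N_{g,d}\,u_v,\tag{2.3}$$
where $u_v$ is a universal polynomial in the hyperplane classes (Lemma 2.5). The system consists of all the equations (2.2), with (2.3) substituted. Its unknowns are the $N_{g,d}$ and the $R_v$.

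**5.** *Universal relations.* Let $\mathfrak A_5=[\mathbb A^1/\mathbb G_m]$ with weight 5. A point of $\mathfrak M(\mathfrak A_5)$ is a curve with a line bundle $H$ and a section of $H^{5}$. We restrict to the open part where $H$ is nef and $\omega^{\log}\otimes H^3$ is ample.

This stack has two basic classes: its virtual class over the Picard stack, and the class of the locus where the section is zero. The equation of $Y$ gives a smooth map $X\to\mathfrak A_5$. Its virtual pullback takes the two classes to the virtual cycles of $X$ and of $Y$.

Take a graph whose vertices and edges are coloured $X$ or $Y$. A *universal class* is obtained as follows.

* At each vertex, put the corresponding basic class, times any polynomial in Chern classes of perfect complexes on the Picard stack.
* Where a $Y$-edge meets an $X$-vertex, impose the vanishing of the section by the Gysin map.
* Glue along each edge with the Gysin map of the diagonal of $\mathfrak A_5$ or of $B\mathbb G_m$, according to its colour, and push forward.

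A *universal relation* is a linear relation among such classes in $A_*(\mathfrak M(\mathfrak A_5))$. Apply $\theta$ and integrate against descendants of $X$. By Lemma 2.5, the result is a polynomial equation in the $N_{g,d}$. Its coefficients come from the theory of $X$ and from degree zero. These are the equations meant in part (iii).

**6.** *The family.* Let $(a,b)$ be $(1,4)$ or $(2,3)$. Choose general forms $F_a,F_b,Q$ of degrees $a,b,5$, and put
$$S=\{F_a=F_b=0\},\qquad Z=S\cap\{Q=0\}.$$
Then $S$ is a K3 surface, and $Z$ is a smooth curve with $\omega_Z=\mathcal O_Z(5)$. Its degree is $d_0=5ab$ and its genus is $g_0=1+25ab/2$.

Let $\mathcal X=\mathrm{Bl}_{S\times0}(X\times\mathbb A^1)$, now with coordinate $t$. Its special fibre is $X'\cup X''$, where $X'=\mathrm{Bl}_SX$ and $X''$ is a $\mathbb P^2$-bundle over $S$. Let $[u:v:w]$ be the fibre coordinates corresponding to $F_a,F_b,t$. The intersection $X'\cap X''=\{w=0\}$ is a $\mathbb P^1$-bundle over $S$.

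Let $\mathcal Y\subset\mathcal X$ be the proper transform of $\{F_aF_b=t^2Q\}$. It meets $X'$ in the disjoint union $Y'$ of $\{F_a=0\}$ and $\{F_b=0\}$. It meets $X''$ in the smooth conic bundle
$$Y''=\{uv=Qw^2\}.$$
This crosses $\{w=0\}$ transversally in two sections $S_1,S_2$. The critical locus of $Y''\to S$ is the curve $\{u=v=Q=0\}$, which we identify with $Z$. It is disjoint from $S_1$ and $S_2$.

We restrict to a Zariski neighbourhood $B$ of $t=0$ over which the other fibres of $\mathcal Y$ are smooth. Put $\mathfrak b=\mathfrak a|_B\times B\mathbb G_m$. The degeneration and the line bundle $H$ give smooth maps from $\mathcal X$ and $\mathcal Y$ to $\mathfrak b$, with $X''=\{x=0\}$. The line bundle $L=\mathcal O(\mathcal Y)=H^5(-2X'')$ is pulled back from $\mathfrak b$. We use the following smooth maps $\mathcal T\to\mathfrak t$:

* $\mathcal X\to\mathfrak b$ and $\mathcal Y\to\mathfrak b$;
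* $\mathcal X\to\mathfrak b\times\mathfrak A$ and $\mathcal X\to\mathrm{Tot}_{\mathfrak b}(L)$, given by the equation of $\mathcal Y$;
* $\mathcal P=\mathbb P(L|_{\mathcal Y}\oplus\mathcal O)\to\mathfrak b\times\mathfrak A$, given by the section along which $\mathcal P$ is glued to $\mathcal X$;
* $\mathcal D=\mathrm{Bl}_{\mathcal Y\times0}(\mathcal X\times\mathbb A^1)\to\mathfrak b\times\mathfrak a$, the new copy of $\mathfrak a$ lying over the $s$-line.

In each case, the part of $\mathcal T$ over $\mathfrak t'=\{x=y=0\}$ is smooth over $\mathfrak t'\times S$.

**7.** *The charge.* For these targets let $\mathfrak B=\mathfrak M(\mathfrak t)$, restricted to curves on which $H$ is nef. Let $\mathfrak B_0$ be its fibre over $t=0$. At a point of $\mathfrak B_0$, either $x$ or $y$ vanishes identically on each component of the curve.

Let $c$ be the $H$-degree of the components with $x\equiv0$, and $c'$ that of the components with $y\equiv0$. Both functions are upper semicontinuous, and $c+c'\ge d$, the total degree. Call the closed set $\{c+c'>d\}$ the *bad locus*. It consists of the points where $x\equiv y\equiv0$ on a component of positive degree. Off the bad locus $c+c'=d$, so $c$ is locally constant there.

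**Lemma 2.1.** *For each target in item 6, and after any base change, $\theta$ annihilates the Chow classes supported over the bad locus. For $\mathcal X\to\mathfrak b$, it annihilates all classes supported over $\{c>0\}$.*

### 2.1. *Weighted classes and gluing*

Let $I$ be a finite set of *legs*. Give each leg a target, $\mathcal X$ or $\mathcal Y$. Let $\mathcal T^I$ be the fibre product of these targets over $B$, and $T^I$ its fibre at a fixed small $t\ne0$. The map $\mathcal T^I\to\mathfrak a^I$ to the fibre power of $\mathfrak a$ over $B$ is smooth.

A *datum* $\mathbf M$ with legs $I$ consists of:

* a Deligne–Mumford stack $M$, proper over $B$, mapping to a finite type $B$-stack $\mathfrak B$ with affine stabilizers;
* a closed bad locus in $\mathfrak B_0$, and a locally constant function $c\geq 0$, with integer values, on its complement;
* a bivariant class $\theta$ for $M\to\mathfrak B$ which annihilates classes over the bad locus after any base change;
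* compatible maps $\mathrm{ev}:M\to\mathcal T^I$ and $\mathfrak B\to\mathfrak a^I$;
* a class $\alpha\in A_*(\mathfrak B\setminus\mathfrak B_0)$.

Lemma 2.1 supplies examples. Insertions, and Gysin maps at markings, may be included in $\theta$.

Let $\xi$ be a class over $\mathfrak B_0$. Restrict it to the complement of the bad locus, multiply by $\varepsilon^c$, and extend the result arbitrarily. Call this $\xi^\varepsilon$. By excision, $\theta(\xi^\varepsilon)$ is well defined. Modulo classes over the bad locus, weighting commutes with proper pushforwards and bivariant operations, because $c$ is locally constant.

The space $\mathcal T^I$ is in general singular over $t=0$. A *model* is a projective toric resolution $\mathfrak z\to\mathfrak a^I$ which is an isomorphism over $t\neq0$. It gives a smooth variety $\mathcal Z=\mathcal T^I\times_{\mathfrak a^I}\mathfrak z$, projective over $B$. Any two models are dominated by a third.

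Let $\Delta\subset B$ be a small disc, so that $H^*(\mathcal Z_\Delta)=H^*(\mathcal Z_0)$. Choose an extension $\bar\alpha$ of $\alpha$ to $\mathfrak B\times_{\mathfrak a^I}\mathfrak z$. For $\gamma\in H^*(\mathcal Z_\Delta)$ put
$$\Phi_{\mathbf M}(\gamma)=\int \mathrm{ev}^*\gamma\cap\theta\big((0^!\bar\alpha)^\varepsilon\big)\in\mathbb Q[\varepsilon].\tag{2.4}$$
This is independent of $\bar\alpha$, since $0^!$ kills classes supported over $t=0$. Pushing $\bar\alpha$ forward shows that it is unchanged when $\gamma$ is pulled back to a higher model. At $\varepsilon=1$ it is the ordinary integral on the general fibre.

The monodromy of $\mathcal Y$ around $t=0$ is unipotent, since the family is semistable. By the Jacobson–Morozov theorem, it is the image of the standard unipotent element under a homomorphism
$$G=\mathrm{SL}_2\to\mathrm{Sp}(H^3(Y)).$$
Fix such a homomorphism. Let $G$ act trivially on $H^*(X)$ and on the even cohomology of $Y$. Then $G$ acts on each $H^*(T^I)$, preserving products and integrals.

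**Lemma 2.2.** *There is a unique $G$-invariant class $[\mathbf M]_\varepsilon\in H^*(T^I)[\varepsilon]$ such that*
$$\Phi_{\mathbf M}(\gamma)=\int_{T^I}[\mathbf M]_\varepsilon\,\gamma$$
*for all models and all $\gamma$.*

Proof: Write the divisor of $t$ on $\mathfrak z$ as $\sum n_k\mathfrak z_k$. The corresponding divisors $\mathcal Z_k$ are smooth and projective, and they cross normally. Put
$$\xi_k=\mathfrak z_k\cdot\bar\alpha,\qquad r_k=\mathrm{ev}_*\theta(\xi_k^\varepsilon)\in H^*(\mathcal Z_k)[\varepsilon].\tag{2.5}$$
For $k\ne l$ we have $\mathfrak z_l\cdot\xi_k=\mathfrak z_k\cdot\xi_l$. The same equality holds after weighting, modulo classes over the bad locus. Hence $r_k$ and $r_l$ agree on $\mathcal Z_k\cap\mathcal Z_l$.

The Mayer–Vietoris spectral sequence of $\mathcal Z_0$ degenerates at $E_2$ [De]. So there is a class $r\in H^*(\mathcal Z_0)[\varepsilon]$ restricting to all the $r_k$. Then
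$$\Phi_{\mathbf M}(\gamma)=\sum_k n_k\int_{\mathcal Z_k}r_k\gamma=\int_{T^I}r\gamma .$$

A monodromy invariant class on $T^I$ is the sum of its $G$-invariant part and of highest weight vectors of positive weight. The latter are orthogonal to all monodromy invariant classes. We may therefore take $[\mathbf M]_\varepsilon$ to be the $G$-invariant part of $r|_{T^I}$.

By the local invariant cycle theorem [BBD, 6.2.9], every $G$-invariant class is the restriction of some $\gamma$, on any model. The pairing on $G$-invariants is nondegenerate. This gives uniqueness and independence of the model. $\square$

Two data with the same legs have a product. Its stacks are $M_1\times_{\mathcal T^I}M_2$ and $\mathfrak B_1\times_{\mathfrak a^I}\mathfrak B_2$. Its bad locus is the union of the two bad loci, and $c=c_1+c_2$. Its class $\alpha$ is the product of $\alpha_1$ and $\alpha_2$ over $B\setminus0$. Its bivariant class is $\theta_1\times\theta_2$, followed by the Gysin map of the relative diagonal of $\mathcal T^I\to\mathfrak a^I$.

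We can also add legs $J$ to a datum, by passing to $M\times_B\mathcal T^J\to\mathfrak B\times_B\mathfrak a^J$.

**Lemma 2.3.** *The class $[\mathbf M]_\varepsilon$ is linear in $\alpha$ and has the following properties.*

*(a) Let $\mathfrak B'\to\mathfrak B$ be a map under which the bad locus and $c$ are pulled back. Moving a bivariant operation or a proper pushforward along this map from $\theta$ to $\alpha$ does not change the class.*

*(b) Forgetting legs corresponds to pushforward, and adding legs to pullback.*

*(c) The class of a product is $[\mathbf M_1]_\varepsilon[\mathbf M_2]_\varepsilon$.*

*(d) If $M$ is instead proper over $B\times\mathbb A^1$, with $\mathfrak B$ also over $B\times\mathbb A^1$, then the Gysin fibres at $s=0$ and $s=1$ have the same class.*

Proof: The operations in (a) take extensions to extensions, and commute with $0^!$ and with weighting. The same is true of the Gysin maps at $s=0,1$, so (d) follows from conservation of number. For forgetting legs, take $\gamma$ in (2.4) to be a pullback.

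For adding legs, choose models with a map $\rho:\mathfrak z'\to\mathfrak z$, and use the extension $\rho^!\bar\alpha$. Write $\rho$ also for the proper map $\mathcal Z'_\Delta\to\mathcal Z_\Delta$ of manifolds. The homology class on $\mathcal Z'_\Delta$ defined by (2.4) is the Gysin pullback of the one on $\mathcal Z_\Delta$. Thus the new functional is $\gamma\mapsto\Phi_{\mathbf M}(\rho_*\gamma)$. The pushforward $\rho_*$ commutes with restriction to the general fibre, which proves (b).

For (c), use the extension $\Delta_{\mathfrak z}^!(\bar\alpha_1\times\bar\alpha_2)$. By functoriality of Gysin maps, its intersection with $\mathfrak z_k$ is
$$\xi_k=\Delta_{\mathfrak z_k}^!(\xi_{1,k}\times\xi_{2,k}).$$
Since $c$ is additive, we may weight the two factors separately. The Gysin map of the diagonal of $\mathcal Z_k$ is that of $\mathfrak z_k$, followed by that of the relative diagonal. So the classes (2.5) satisfy $r_k=r_{1,k}r_{2,k}$, and we may take $r=r_1r_2$. On the general fibre, $r_1$ and $r_2$ have only nonnegative weights. The weight zero part of their product is therefore the product of their weight zero parts. $\square$

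### 2.2. *The fake invariants*

Consider the datum of unmarked stable maps to $\mathcal Y$ of genus $g$ and degree $d>0$. Take $\mathfrak t=\mathfrak b$, let $\alpha$ be the fundamental class, and use no legs. We define $N_{g,d}(\varepsilon)$ to be its class. Then $N_{g,d}(1)=N_{g,d}$.

In the following lemmas, *the true class* of a datum is the pushforward of its virtual cycle on the general fibre. Its $G$-invariant part is $[\mathbf M]_1$.

**Lemma 2.4.** *The class $[\mathbf M]_\varepsilon$ equals the true class in each of these cases:*

*(a) maps to $\mathcal X$ over $\mathfrak b$, with any insertions, and with legs in $\mathcal Y$ imposed by the Gysin map of $\mathcal Y\subset\mathcal X$;*

*(b) connected maps to $\mathcal Y$ or $\mathcal P$ of $H$-degree zero, with legs evaluated in $\mathcal Y$.*

Proof: In (a), $\xi^\varepsilon-\xi$ can be chosen supported over $\{c>0\}$, so Lemma 2.1 applies. In (b), $c=0$. Thus the class is independent of $\varepsilon$ in both cases. In (a), the true class is restricted from $X^I$. In (b), it is the pushforward of an even class along the small diagonal of $Y$. Both are $G$-invariant. $\square$

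**Lemma 2.5.** *Let $\mathbf M$ be a datum of connected maps to $\mathcal Y$ or $\mathcal P$, of genus $g$ and $H$-degree $d>0$, with legs evaluated in $\mathcal Y$. Let $\theta$ be the virtual pullback, all insertions being included in $\alpha$. There is a polynomial $u$ in the hyperplane classes of $Y^I$, depending only on $\alpha$, such that the true class is $N_{g,d}\,u$ and*
$$[\mathbf M]_\varepsilon=N_{g,d}(\varepsilon)\,u.$$

Proof: Let $M\to\mathfrak B$, with virtual pullback $\theta$, now denote the datum defining $N_{g,d}(\varepsilon)$. Let $\mathfrak C\to\mathfrak B$ be the universal curve. The stack $\mathfrak B\setminus\mathfrak B_0$ is open in the product of a Picard stack and $B\setminus0$. So it is smooth and irreducible.

*Step 1: reduction to powers of the universal curve.* The bundle $\mathcal P$ is pulled back from $\mathfrak b$, so it defines a $\mathbb P^1$-bundle on $\mathfrak C$. Let $\mathfrak K\to\mathfrak B$ be the proper stack of marked stable maps to this bundle which have genus $g$ and degree one over each component of the curve. When the target is $\mathcal Y$, use maps to $\mathfrak C$ itself.

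The moduli space of $\mathbf M$ is $M\times_{\mathfrak B}\mathfrak K$. The contraction onto $\mathfrak C$ removes only rational trees. Hence the obstruction theory in the $\mathcal Y$-direction is pulled back from $M$.

By Lemma 2.3(a), we may move the virtual pullback in the $\mathbb P^1$-direction into $\alpha$, and then push forward along $\mathfrak K\to\mathfrak C^I$. We may thus assume that the datum is $M\times_{\mathfrak B}\mathfrak C^I\to\mathfrak C^I$, with bivariant class $\theta$.

Let $\alpha$ have relative dimension $e$ over $\mathfrak B$. Since $M$ has virtual dimension zero over $B$, only $\gamma\in H^{2e}(\mathcal Z_\Delta)$ contribute. Define $u$ by requiring $\int_{Y^I}u\prod H_i^{k_i}$ to be the degree of $\prod H_i^{k_i}\cap\alpha$ on a general fibre of $\mathfrak C^I\to\mathfrak B$.

*Step 2: flattening.* We may shrink $\mathfrak B$ so that its curves are polarized. It is then a quotient stack. As in [EG], we may compute on an algebraic space $U$, open in a vector bundle over $\mathfrak B$, whose complement has large codimension. Let $\bar U\subset U$ be the closure of the part over $t\ne0$.

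Over $U$, represent $\alpha$ by a cycle. Let $W$ be the closure, in the chosen model, of one of its components. It is projective over its image $V\subset\bar U$. By flattening, there is a projective birational map $V'\to V$ for which the proper transform $p:W'\to V'$ is flat. Then
$$\theta\big((0^![W'])^\varepsilon\big)=p^*z,\qquad z=\theta\big((0^![V'])^\varepsilon\big).$$

If $V\ne\bar U$, the fibres of $p$ have dimension greater than $e$, so $p_*(\mathrm{ev}^*\gamma\cap p^*z)=0$. If $V=\bar U$, then $z$ pushes forward to the pullback of the zero-cycle which defines $N_{g,d}(\varepsilon)$. In this case
$$p_*(\mathrm{ev}^*\gamma\cap p^*z)=\varphi\, z,\qquad \varphi(m)=\int_{W'_m}\mathrm{ev}^*\gamma .$$
It remains to compute $\varphi(m)$ at a point $m$ of $M\times_{\mathfrak B}V'$ over $t=0$.

*Step 3: the fibre integral.* Choose a holomorphic disc in $V'$, centred at the image of $m$, whose other points correspond to smooth curves with $t\ne0$. We get a family of curves $\mathcal C$ over the disc, with a map to $\mathfrak b$.

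The stable map $m$ is a section of the submersion $\mathcal Y\times_{\mathfrak b}\mathcal C\to\mathcal C$ over the compact central fibre. After shrinking the disc, it extends to a *continuous* section. Since $\mathcal Z=\mathcal Y^I\times_{\mathfrak a^I}\mathfrak z$, the map $\mathrm{ev}$ then extends continuously to the pullback of $W'$ to the disc.

By flatness, $\varphi(m)$ equals the integral over a nearby fibre. That fibre is a cycle in $C^I$, where $C$ is a smooth curve with a continuous map to a smooth quintic. This map pulls the hyperplane class back to $c_1(H)$, and kills $H^3(Y)$. Thus only the Künneth components of $\gamma$ that are polynomials in the $H_i$ contribute. They contribute their degrees on the general fibre of $W$.

Summing over $W$ gives $\Phi_{\mathbf M}(\gamma)=N_{g,d}(\varepsilon)\int u\gamma$. The same computation on a smooth fibre of $\mathcal Y$, with $\gamma\in H^*(Y^I)$ arbitrary, gives the true class. $\square$

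**Theorem 2.6.** *The $N_{g,d}(\varepsilon)$ extend to a solution of all the equations (2.2).*

Proof: A vertex $v$ over $X$ defines a datum $\mathbf M_v$. Its target is $\mathcal X\to\mathfrak b\times\mathfrak A$, its class is $\alpha_v$ capped with the insertions, and its legs are the contact points. Set
$$R_v(\varepsilon)=[\mathbf M_v]_\varepsilon .$$
This depends only on $v$ and its insertions, and not on the equation in which $v$ occurs. A vertex over $P$ similarly defines a datum with target $\mathcal P$. By Lemmas 2.4(b) and 2.5, its class is $C_v$ with $N_{g,d}$ replaced by $N_{g,d}(\varepsilon)$.

Fix one equation (2.2), and consider stable maps to the fibres of $\mathcal D\to B\times\mathbb A^1$. Use the pullback of the class $\alpha$ of item 3, for the copy of $\mathfrak a$ over the $s$-line. Include the insertions in $\theta$. At each marking of $J$, include the Gysin map of $\mathcal Y\times\mathbb A^1\subset\mathcal D$, and treat the marking as a leg in $\mathcal Y$.

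The fibre at $s=1$ is a datum of maps to $\mathcal X$ over $\mathfrak b$. By Lemma 2.4(a), its class is the true left side $A$.

At $s=0$ apply (2.1). Over the term indexed by $\Gamma$, the moduli space is the fibre product of the spaces $M_v$, with one copy of $\mathcal Y$ for each edge. The base maps smoothly to the fibre product of the $\mathfrak B_v$ over copies of $\mathfrak a$, by forgetting the identifications of line bundles at the nodes.

The normalization sequence of the curve compares the obstruction theories, as in the usual splitting axiom [Be]. It shows that this smooth pullback followed by $\theta$ is $\prod_v\theta_v$ followed by the Gysin maps of the relative diagonals of $\mathcal Y\to\mathfrak a$. So this term is the product of the data $\mathbf M_v$, after adding the missing legs to each factor and then forgetting the edge legs.

By Lemma 2.3(a)–(c), its class is
$$m_\Gamma\,\mathrm{pr}_*\prod_v[\mathbf M_v]_\varepsilon .$$
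Lemma 2.3(d) now gives (2.2). $\square$

**Theorem 2.7.** *The $N_{g,d}(\varepsilon)$ satisfy every universal relation.*

Proof: Use the target $\mathcal X\to\mathrm{Tot}_{\mathfrak b}(L)$. Over $B\setminus0$, its base is $\mathfrak M(\mathfrak A_5)\times(B\setminus0)$. So a universal relation, together with any descendant insertions, gives a linear relation among the weighted classes of its graph terms.

As in the preceding proof, each term is obtained by gluing vertex data. An edge is imposed by taking the product with the diagonal datum $\mathcal T\to\mathcal T^2$ over $\mathfrak a$, for $\mathcal T=\mathcal X$ or $\mathcal Y$. This datum has $c=0$, and its class is the class of the diagonal. By Lemma 2.3, each term is therefore the usual contraction of its weighted vertex classes.

At an $X$-vertex, move the virtual pullback which defines the basic class into $\theta$. Lemma 2.4(a) shows that the vertex class is unchanged. At a $Y$-vertex, Lemmas 2.4(b) and 2.5 show that the only change is the replacement of $N_{g,d}$ by $N_{g,d}(\varepsilon)$. $\square$

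It remains to show that the deformation is not constant.

**Theorem 2.8.** *If $g<g_0$ or $d<d_0$, then $N_{g,d}(\varepsilon)=N_{g,d}$. Moreover*
$$N_{g_0,d_0}(\varepsilon)=N_{g_0,d_0}+(-1)^{g_0-1}(\varepsilon^{d_0}-1).$$

Proof: Apply (2.1) in the $t$-direction. It shows that $N_{g,d}(\varepsilon)$ is given by the degeneration formula for $Y'\cup Y''$, with each term multiplied by $\varepsilon^c$. Here $c$ is the total $H$-degree on $Y''$.

Consider a vertex over $Y''$ of positive $H$-degree. The critical locus of $Y''\to\mathfrak A\times S$ is $Z$. By Lemma 2.10 below, the virtual cycle of the vertex is supported on maps with a component covering $Z$. So it vanishes unless the genus is at least $g_0$ and the degree is at least $d_0$. This proves the first assertion.

Now let $(g,d)=(g_0,d_0)$. In a nonzero term with $c>0$, one vertex carries all the $H$-degree. Maps to $Y'$ of degree zero are constant and have no contact points. Hence the graph is a single vertex over $Y''$, without contact points.

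A map in the supporting locus has a component mapping birationally to $Z$. This component carries all the genus, and any other component maps to a fibre of the conic bundle. Every curve in such a fibre meets $S_1+S_2$ positively. But $Z$ misses $S_1+S_2$, and the total intersection number is zero. So the other components are contracted, and stability excludes them. The supporting locus is thus the single point $[Z]$.

We compute the localized class in the open set of embedded smooth curves in $Y''\setminus(S_1\cup S_2)$. The group $\mathbb G_m$ acts on $(u,v)$ with weights $(1,-1)$ and preserves the cosection. The normal bundle of $Z$ is $\mathcal O_Z(a)\oplus\mathcal O_Z(b)$, with these weights. So $[Z]$ is an isolated fixed point with no fixed deformations or obstructions. By Riemann–Roch,
$$\chi(\mathcal O_Z(a))=-\chi(\mathcal O_Z(b))=\tfrac52\,ab(a-b),$$
which is $-30$ or $-15$ in the two cases.

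Let $\tau$ be the equivariant parameter. Torus localization for cosection localized cycles [CKL] gives the contribution
$$\tau^{-\chi(\mathcal O_Z(a))}(-\tau)^{-\chi(\mathcal O_Z(b))}=(-1)^{\chi(\mathcal O_Z(a))}=(-1)^{g_0-1}.$$
It is counted with weight $\varepsilon^{d_0}$, and all other terms have weight 1. $\square$

Theorems 2.6–2.8 prove the Theorem of Section 1.

**Corollary 2.9.** *Conjecture 1 of [MP] is false. The degeneration equations and all universal relations do not determine $N_{51,20}$, even if one is also given every $N_{g,d}$ with $g\le50$ or $d\le19$.*

For instance, $\varepsilon=0$ gives a rational solution in which $N_{51,20}$ is lowered by exactly one.

### 2.3. *The vanishing lemma*

Let $\mathcal T\to\mathfrak t$ be smooth. Let $\mathfrak t'\subset\mathfrak t$ be closed, with preimage $\mathcal T'$, and let $q:\mathcal T'\to S$ be a morphism with $H=q^*\mathcal O_S(1)$.

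Let $V$ be a smooth connected stack carrying a family of prestable curves $C$ with a map to $\mathfrak t$. Suppose that $C'\subset C$ is a flat nodal subfamily, consisting of components of the fibres, which maps to $\mathfrak t'$ and has positive $H$-degree. Let $M_V$ be the stack of stable lifts to $\mathcal T$.

**Lemma 2.10.** *The class $\theta[V]$ is localized by a cosection to the locus of maps $f$ with the following property: every component of $C'$ not contracted by $qf$ maps into the critical locus of $\mathcal T'\to\mathfrak t'\times S$. In particular, $\theta[V]=0$ if this morphism is smooth.*

Proof: Let $\sigma$ be a nowhere vanishing 2-form on $S$. At a point $f$, consider
$$H^1(C,f^*T_{\mathcal T/\mathfrak t})\to H^1(C',f^*T_{\mathcal T'/\mathfrak t'})\xrightarrow{dq}H^1(C',(qf)^*T_S)\to H^1(C',\omega_{C'})\to\mathbb C.$$
The third map is contraction with $\sigma$ and $d(qf)$, and the fourth is the trace. These maps are defined in families. They give a cosection of the relative obstruction sheaf of $M_V\to V$.

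It is pulled back from the standard cosection on the space of maps from $C'$ to $S$ over $V$. That cosection vanishes on the obstructions coming from deformations of the curve [KL, Section 6]. Hence ours vanishes on the image of $T_V$, and descends to the absolute obstruction sheaf.

The first map above is surjective. By Serre duality, the composite of the others is given by the section
$$\sigma\big(d(qf),dq(\,\cdot\,)\big)\in H^0\big(C',\omega_{C'}\otimes f^*\Omega_{\mathcal T'/\mathfrak t'}\big).$$
This section is nonzero at any smooth point where $d(qf)\ne0$ and $dq$ is surjective. Thus the cosection is surjective outside the stated locus. By [KL], the normal cone lies in the kernel of the cosection there, and the virtual cycle localizes.

If $\mathcal T'\to\mathfrak t'\times S$ is smooth, the locus is empty, because $qf$ has positive degree on $C'$. The cone then lies in the kernel of a surjection onto a trivial line bundle, so its intersection with the zero section vanishes. The assertion about the cone is local in the smooth topology, so this also holds when $V$ is an Artin stack. $\square$

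*Proof of Lemma 2.1.* Virtual pullback commutes with projective pushforward and with pullback to vector bundles. By the definition of the Chow groups and resolution of singularities, it suffices to show that $\theta[V]=0$ for a smooth connected stack $V$ mapping to the locus in question.

For the bad locus, take the components of the generic curve on which $x\equiv y\equiv0$, and let $C'$ be their closure. The nodes joining them to the other components persist over $V$. Normalizing along these nodes splits the family, so $C'$ is a flat nodal subfamily. It has positive $H$-degree and maps to $\mathfrak t'=\{x=y=0\}$. By item 6, $\mathcal T'\to\mathfrak t'\times S$ is smooth. Lemma 2.10 gives $\theta[V]=0$.

For $\mathcal X\to\mathfrak b$ and the locus $\{c>0\}$, take instead the components with $x\equiv0$, and $\mathfrak t'=\{x=0\}$. Then $\mathcal T'=X''$. Both $X''$ and its divisor $\{w=0\}$ are smooth over $S$. So $\mathcal T'\to\mathfrak t'\times S$ is again smooth, and Lemma 2.10 applies. $\square$
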